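\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teor]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\QQ{\mathcal{Q}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\wh{\widehat}
\title{On the compatibility of the devil's staircases of critical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a monotone family of critical circle maps the rotation number is locked at rational values on intervals of full total length. In 1983 Jensen, Bak and Bohr found numerically that the remaining, unlocked, set has dimension about $0.87$ when the critical point is cubic, and conjectured that this dimension does not depend on the family. We prove the universality of the dimension for $C^3$ families of any odd critical order. Near every unlocked parameter, the map which matches equal rotation numbers in two families is H\"older with every exponent less than $1$, and so is its inverse. Hence the Hausdorff dimension and the local box dimensions of the unlocked set depend only on the critical order. For families with negative Schwarzian derivative so do the box dimensions over a whole period. For $C^4$ families the matching map is differentiable at every unlocked parameter. As in work of Lomonaco and Petersen, the regularity of a map between two parameter spaces is read off from conjugacies between the corresponding dynamical systems, with bounds that survive parabolic degeneration.
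\end{abstract}

\section{Introduction}
An orientation preserving homeomorphism of the circle $\T=\R/\Z$, with lift $F$, has a rotation number $\rho(F)=\lim F^n(x)/n$. In the Arnold family
$$F_t(x)=x+t-\frac{1}{2\pi}\sin 2\pi x$$
the function $t\mapsto\rho(F_t)$ is a \emph{devil's staircase}. It is continuous and non-decreasing, and it takes each rational value on a non-degenerate interval, called a \emph{tongue}. The parameters with irrational rotation number form the \emph{unlocked set}. Each $F_t$ has a cubic critical point, and the family is the standard model for the passage from quasiperiodic motion to chaos.

Jensen, Bak and Bohr \cite{JBB} computed the widths of the tongues. They found that the unlocked set has box dimension close to $0.87$, obtained the same value in other families with a cubic critical point, and conjectured that the dimension is universal. Shortly before, Shenker \cite{Sh} had observed that tongues accumulate on the golden mean parameter at a universal rate. Renormalization was proposed as the explanation of both observations \cite{CJKP,La}.

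\'Swi\k{a}tek \cite{Sw} proved that the unlocked set has measure zero. Graczyk and \'Swi\k{a}tek \cite{GS} estimated the relative sizes of tongues up to bounded factors, and deduced that the Hausdorff dimension lies in $[1/3,1)$. Such estimates lose a constant at each level of the continued fraction, so they cannot compare the dimensions of two families. For real analytic maps Yampolsky \cite{Ya} proved that renormalization is hyperbolic, which accounts for Shenker's rate. Universality of the dimension for analytic families is expected from his theorem, although we know of no written derivation. For finitely smooth maps, what is available is rigidity in dynamical space: maps with the same critical order and the same irrational rotation number are $C^1$ conjugate if they are analytic \cite{KT}, if they are $C^4$ \cite{GMdM}, or if they are $C^3$ and the rotation number has bounded type \cite{GdM}. To our knowledge the universality of the dimension has remained open.

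A similar question arises for copies of the Mandelbrot set. Lyubich \cite{Ly} controlled the dilatation of the map between two copies by the moduli of fundamental annuli, and these degenerate at the parabolic root of a satellite copy. Lomonaco and Petersen \cite{LP} avoided the moduli altogether. They showed that the map between the parameter spaces is no more distorted than an equivalence between two corresponding dynamical systems, and they built such equivalences with distortion bounded up to the root. (For another recent quasiconformality theorem in parameter space see \cite{FS}.) In this paper we prove analogous estimates on the circle, where parabolic parameters sit at both ends of every tongue.

More precisely, fix an odd integer $d\geq3$. A \emph{critical circle map} of order $d$ is an orientation preserving $C^3$ homeomorphism of $\T$ with exactly one critical point $c$, near which a lift has the form
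$$F(x)=F(c)+\varphi(x-c)^d,$$
with $\varphi$ a $C^3$ diffeomorphism fixing $0$. We call the map $C^4$ if $F$ and $\varphi$ are $C^4$. A \emph{family} $f$ consists of lifts $F_t$ of such maps, with $t$ in a compact interval $\Lambda_f$, such that:
\begin{enumerate}
\item[(F1)] $c_t$, $F_t$ and $\varphi_t$ depend continuously on $t$, the last two in the $C^3$ topology, with $\varphi_t$ defined on a fixed interval around $0$;
\item[(F2)] for some $\kappa\geq1$, all $x$ and all $t_1<t_2$,
$$\kappa^{-1}(t_2-t_1)\leq F_{t_2}(x)-F_{t_1}(x)\leq\kappa(t_2-t_1).$$
\end{enumerate}
For instance $F_t=F+t$ is a family. Write $\rho_f(t)=\rho(F_t)$, and let $E_f$ be the set of interior points of $\Lambda_f$ where $\rho_f$ is irrational.

A \emph{word of level} $m\geq0$ is a sequence of integers $w=(a_0,\dots,a_{m+1})$ with $a_i\geq1$ for $i\geq1$. For $x\in[0,1]$ let $[w|x]$ be the continued fraction $[a_0;a_1,\dots,a_m,a_{m+1}+x]$. The \emph{cylinder} $E_f[w]$ is the set of $t\in E_f$ with $\rho_f(t)=[w|x]$ for some $x$, and $x$ is the \emph{tail} of $t$.

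Proposition \ref{real} below attaches an integer $n_0(f)\geq0$ to each family, with $n_0(f)=0$ if all $F_t$ have negative Schwarzian derivative. We call $w$ \emph{deep} for $f$ if $m\geq n_0(f)$ and all the numbers $[w|x]$, $0\le x\le1$, are interior to $\rho_f(\Lambda_f)$. If $w$ is deep for $f$ and $\wt w$ is deep for a second family $g$, there is a unique bijection
$$\xi:E_f[w]\longrightarrow E_g[\wt w]$$
which preserves tails. It is increasing when the two levels have the same parity, and it preserves rotation numbers when $w=\wt w$.

We call a bijection \emph{almost bi-Lipschitz} if it and its inverse are H\"older with every exponent less than $1$. Our main result is:

\begin{teor}\label{main}
Let $f$ and $g$ be families of the same order $d$, and let $w$ and $\wt w$ be deep words for $f$ and $g$ whose levels have the same parity. Then $\xi:E_f[w]\to E_g[\wt w]$ is almost bi-Lipschitz.
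\end{teor}

Theorem \ref{main} is obtained by combining Theorem \ref{dyn} with Theorem \ref{transfer} and Lemma \ref{noble}.

\begin{cor}[Universality of the dimension]\label{dim}
There are numbers $D_H(d)$, $\underline D(d)$ and $\overline D(d)$ such that for every family $f$ of order $d$:
\begin{enumerate}
\item $E_f\cap U$ has Hausdorff dimension $D_H(d)$ for every open interval $U$ which meets $E_f$;
\item $E_f\cap U$ has lower and upper box dimensions $\underline D(d)$ and $\overline D(d)$ for every sufficiently small open interval $U$ around a point of $E_f$.
\end{enumerate}
\end{cor}
\begin{proof}
Almost bi-Lipschitz maps preserve each of the three dimensions. So each takes one value on all deep cylinders of even level, in all families of order $d$, and one value on those of odd level. The two values agree, since a deep cylinder contains one of the opposite parity.

By Lemma \ref{speed}(3), the deep cylinders containing $t\in E_f$ form a basis of neighbourhoods of $t$ in $E_f$. Hence $E_f\cap U$ is a non-empty countable union of deep cylinders, which gives (1). For small $U$ it lies between two deep cylinders, which gives (2).
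\end{proof}

\begin{cor}\label{period}
Let $f$ and $g$ be families of order $d$ with negative Schwarzian derivative, such that $[0,1]$ is interior to the ranges of $\rho_f$ and $\rho_g$. Then the bijection
$$E_f\cap\rho_f^{-1}[0,1]\longrightarrow E_g\cap\rho_g^{-1}[0,1]$$
preserving rotation numbers is almost bi-Lipschitz. Both sets have box dimensions $\underline D(d)$ and $\overline D(d)$.
\end{cor}
\begin{proof}
The rotation numbers in $(1/2,1)$ are those of the word $(0,1)$, which is deep. Those in $(0,1/2)$ come from the same word in the reflected family $x\mapsto1-F_{-t}(-x)$. The two pieces are separated by the tongue $1/2$, so the first claim follows from Theorem \ref{main}. The two pieces are also almost bi-Lipschitz equivalent to each other, so their union has the same box dimensions as either one.
\end{proof}

The Arnold family has negative Schwarzian derivative, so Corollary \ref{period} covers the set measured in \cite{JBB}. Tongues are the gaps of the unlocked set. Thus corresponding tongues $T$ and $\wt T$ in Corollary \ref{period} satisfy $\log|\wt T|/\log|T|\to1$ as the denominator of the rotation number tends to infinity.

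With slightly more smoothness the map $\xi$ has a derivative.

\begin{teor}\label{derivative}
In Theorem \ref{main} let $w=\wt w$, $t_0\in E_f[w]$ and $s_0=\xi(t_0)$. Suppose that, uniformly on $\R$,
$$F_{t_0+\tau}=F_{t_0}+\tau v+o(\tau),\qquad G_{s_0+\tau}=G_{s_0}+\tau\wt v+o(\tau),$$
where $G_s$ denotes the lifts in the family $g$. Suppose also that $F_{t_0}$ and $G_{s_0}$ are $C^4$, or that their rotation number has bounded type. Then $(\xi(t)-s_0)/(t-t_0)$ has a finite positive limit as $t\to t_0$ in $E_f[w]$.
\end{teor}

\begin{cor}[Universality of the scaling ratios]
In Theorem \ref{derivative} let $t_n$ and $s_n$ be the left endpoints of the tongues of the $n$-th convergent of $\rho_f(t_0)$ in the two families. Then
$$\frac{t_n-t_0}{t_{n+1}-t_0}\Big/\frac{s_n-s_0}{s_{n+1}-s_0}\longrightarrow1 .$$
\end{cor}
\begin{proof}
The continuous extension of $\xi$ to the closure of the cylinder sends $t_n$ to $s_n$ for large $n$, and has the same derivative at $t_0$.
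\end{proof}

In particular Shenker's rate passes from analytic families to $C^3$ families which are differentiable in the parameter.

\subsection{Strategy of the proof}
We never study the action of renormalization in the parameter direction. As in \cite{LP}, the estimates are made in dynamical space (Section \ref{sow}) and then moved to parameter space without loss (Section \ref{reap}).

For $t\in E_f[w]$ the first return maps of $F_t$ and $G_{\xi(t)}$ near their critical points are conjugate by a homeomorphism $H_t$. We need bounds on $H_t$ which are uniform in $t$. The rigidity theorems do not state such bounds, and compactness does not supply them: a large entry in the tail means that a return map is nearly parabolic, and these maps accumulate on maps with rational rotation number.

We therefore measure the distortion of $H_t$ level by level, and it turns out to be almost subadditive. A single level costs a bounded amount, however close it is to being parabolic. At a deep level which is not followed too soon by a large entry, compactness is available, and rigidity for \emph{analytic} maps shows that the average cost is small. An entry $b$ spoils only a small multiple of $\log b$ levels. This gives Theorem \ref{dyn}.

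In \cite{LP} the passage to parameter space goes through a Beltrami disk and a holomorphic motion. On the circle it can be made with the order structure. A change $\tau$ of the parameter moves every point in the same direction by about $\tau$. Seen through $H_t$, this displacement is at most $\omega(C\tau)$, where $\omega$ is the modulus of continuity of $H_t$, and a parameter change of that size in the other family dominates it. So $\xi$ inherits the modulus $\omega$ (Theorem \ref{transfer}). Comparisons of this kind go back to the work of Brunovsk\'y \cite{Br} and Herman \cite{He} on diffeomorphisms close to rotations. In Section \ref{der} we sharpen the comparison by a change of coordinates, and obtain the derivative.

\begin{remark}
We do not prove that the three numbers in Corollary \ref{dim} coincide, nor that $\xi$ is bi-Lipschitz. Without a hypothesis on the Schwarzian derivative our box dimension statement is only local. Some restriction on the words in Theorem \ref{main} is to be expected: if at the end of a tongue the graph touches the diagonal to order four, the rotation number leaves the tongue like $\tau^{3/4}$ and not like $\tau^{1/2}$.
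\end{remark}

\subsection{Preliminaries}
We write $|I|$ for the length of an interval and $DF$ for a derivative. The notation $a\asymp b$ means that $a/b$ is bounded above and below by positive constants depending only on the families and words under discussion.

\subsubsection{Rotation numbers in a family}
The function $\rho_f$ is continuous and non-decreasing, and $|F^n(x)-x-n\rho(F)|<1$ for all $x$ and $n$.

\begin{lemma}\label{speed}
Let $f$ be a family.
\begin{enumerate}
\item For each $q\geq1$ there is $L_q$ such that, for $t_1<t_2$,
$$\kappa^{-1}(t_2-t_1)\leq F^q_{t_2}-F^q_{t_1}\leq L_q(t_2-t_1).$$
\item If $\rho_f(t)$ is irrational, $0<\delta\leq\kappa$ and $t\pm\delta\in\Lambda_f$, then
$$\rho_f(t+\delta)-\rho_f(t-\delta)\geq\delta^2/(2\kappa^2).$$
\item An irrational value is taken at most once. A rational value interior to the range is taken on a non-degenerate interval.
\end{enumerate}
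\end{lemma}
\begin{proof}
(1) follows by induction from (F2), since the maps are increasing and uniformly Lipschitz.

(2) Put $\eta=\delta/\kappa$. By the pigeonhole principle there are $x\in\R$, $p\in\Z$ and $1\le n\leq2/\eta$ with $|F_t^n(x)-x-p|<\eta$. Suppose $p/n<\rho_f(t)$; the other case is symmetric. Then $F^n_t(y)>y+p$ for all $y$, so $n\rho_f(t+\delta)\geq p+\eta$ by (1). Also $F^n_{t-\delta}(x)<x+p$, so $n\rho_f(t-\delta)\leq p$. The difference of the rotation numbers is at least $\eta/n$.

(3) The first claim follows from (2). If $\rho_f(t)=p/q$, the function $F_t^q(x)-x-p$ has a zero. It is not identically zero, because $F_t^q$ has a critical point. So it changes sign for all nearby parameters on one side of $t$.
\end{proof}

\subsubsection{Dynamical partitions and real bounds}
Let $F$ be a member of a family with irrational rotation number $[a_0;a_1,a_2,\dots]$ and convergents $p_n/q_n$. Let $I_n$ be the interval with endpoints $c$ and $F^{q_n}(c)-p_n$, and let $J_n=I_n\cup I_{n+1}$. We use the same letters for intervals and maps on $\R$ and for their projections to $\T$. The \emph{generators of level} $n$ are the commuting maps
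$$F^{q_n}-p_n\qquad\textrm{and}\qquad F^{q_{n+1}}-p_{n+1}.$$
The first return map to $J_n$ is the second generator on $I_n$ and the first generator on $I_{n+1}$. The intervals
$$F^j(I_n),\ 1\leq j\leq q_{n+1},\qquad\qquad F^j(I_{n+1}),\ 1\leq j\leq q_n,$$
are the \emph{atoms} of a partition $\QQ_n$ of $\T$. It is the image under $F$ of the usual dynamical partition. We call the two lists the \emph{long} and the \emph{short tower} of level $n$. Their last atoms, the \emph{tops}, tile $J_n$. The short tower of level $n$ is an initial part of the long tower of level $n+1$.

The partition $\QQ_{n+k}$ refines $\QQ_n$, and moving along a tower of level $n$ sends atoms of $\QQ_{n+k}$ to atoms of $\QQ_{n+k}$. With $a=a_{n+2}$, the atoms of $\QQ_{n+1}$ in $J_n$ are $F^{q_{n+1}}(I_{n+2})$ and
$$\Delta_i=F^{q_n+iq_{n+1}}(I_{n+1}),\qquad0\leq i\leq a.$$

\begin{prop}[Real bounds]\label{real}
For each family $f$ there are $C>1$, $\mu<1$ and $n_0(f)\ge0$ such that the following hold for all members with irrational rotation number and all $n\geq0$.
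\begin{enumerate}
\item[(R1)] The ratio of the lengths of two adjacent atoms of $\QQ_n$ is at most $C$. The numbers $|I_n|/|I_{n+1}|$ and $|I_0|$ lie in $[C^{-1},C]$. Every atom of $\QQ_n$ has length at most $C\mu^n$.
\item[(R2)] Let $K_n$ be the interval concentric with $F(I_n)$ and $1+1/C$ times as long. For $0\leq j<q_{n+1}$ the map $F^j$ is a diffeomorphism on $K_n$, and $DF^j(x)/DF^j(y)\leq C$ for $x,y\in K_n$.
\item[(R3)] If $n\geq n_0(f)$, then for $0\leq i\leq a$
$$C^{-1}|J_n|\leq|\Delta_i|\cdot\min(i+1,\,a+1-i)^2\leq C|J_n|.$$
\end{enumerate}
If all members have negative Schwarzian derivative one can take $n_0(f)=0$.
\end{prop}

This is classical; see \cite{Sw}, \cite[Sections 3 and 4, Appendices A and B]{dFdM} and the book \cite{dFG}. Item (R1) is the theorem of Herman and \'Swi\k{a}tek, and (R2) follows from it by the Koebe principle. Item (R3) is Yoccoz's lemma on almost parabolic maps. It applies when $F^{q_{n+1}}$ has negative Schwarzian derivative on $I_n$, which is the case once the atoms are small. The proofs use the map only through bounds on the data in (F1), so the constants are uniform over a family.

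By (R1), both tops of level $n$ have length $\asymp|J_n|\asymp|J_{n+1}|$. By (R2), every atom is carried to the top of its tower with bounded distortion.

\subsubsection{Rigidity}
By Yoccoz's theorem \cite{Yo}, a critical circle map with irrational rotation number is topologically conjugate to a rotation. We shall also use the following result.

\begin{teor}[\cite{KT,GMdM,GdM}]\label{rigid}
Let two critical circle maps have the same odd order and the same irrational rotation number. If both are $C^4$, or if the rotation number has bounded type, then the conjugacy matching their critical points is a $C^1$ diffeomorphism.
\end{teor}

The proof of Theorem \ref{main} needs only the real analytic case.

\section{Sowing in dynamical space}\label{sow}
Fix $f$, $g$, $w$ and $\wt w$ as in Theorem \ref{main}, with levels $m$ and $\wt m$, and a constant $\kappa$ valid for both families. Objects belonging to $g$ carry a tilde. The words determine the convergents up to index $m+1$ and $\wt m+1$, so for all parameters we may put
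$$A_t=F_t^{q_m}-p_m,\qquad B_t=F_t^{q_{m+1}}-p_{m+1},$$
and define $\wt A_s$ and $\wt B_s$ likewise.

Let $t\in E_f[w]$ have tail $x=[0;b_1,b_2,\dots]$, and let $s=\xi(t)$. Let $\Psi$ and $\wt\Psi$ be the increasing homeomorphisms of $\R$ which commute with integer translations, send the critical points to $0$, and conjugate $F_t$ and $G_s$ to translations. Then $\Psi$ conjugates $A_t$ and $B_t$ to the translations by
\begin{equation}\label{alpha}
\alpha=q_m\rho_f(t)-p_m\qquad\textrm{and}\qquad-x\alpha.
\end{equation}
The same holds for $g$ with a number $\wt\alpha$, which has the sign of $\alpha$ by the parity assumption. Hence
$$H_t=\wt\Psi^{-1}\circ\Big(\frac{\wt\alpha}{\alpha}\Psi\Big)$$
is an increasing homeomorphism of $\R$ which matches the critical points and satisfies
$$H_t\circ A_t=\wt A_s\circ H_t,\qquad H_t\circ B_t=\wt B_s\circ H_t .$$
It conjugates the first return maps to $J_m$ and $\wt J_{\wt m}$. So it maps $J_{m+i}$ onto $\wt J_{\wt m+i}$, and it maps the atoms of $\QQ_{m+i}$ in $J_m$ onto the atoms of $\wt\QQ_{\wt m+i}$ in $\wt J_{\wt m}$.

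\subsection{Comparing the two sequences of partitions}
For $i\geq0$ and $k\geq1$ define
$$\Phi_k(i)=\max_\Delta\left|\log\left(\frac{|H_t(\Delta)|}{|\wt J_{\wt m+i}|}\Big/\frac{|\Delta|}{|J_{m+i}|}\right)\right|,$$
where $\Delta$ runs over the atoms of $\QQ_{m+i+k}$ in $J_{m+i}$.

\begin{lemma}\label{sub}
There is $C_0$ such that for all $t\in E_f[w]$, $i\geq0$ and $k,l\geq1$,
$$\Phi_1(i)\leq C_0\qquad\textrm{and}\qquad\Phi_{k+l}(i)\leq\Phi_k(i)+\Phi_l(i+k)+C_0 .$$
\end{lemma}
\begin{proof}
Both maps have the same entry $a=b_{i+1}$ at the level in question. So (R3) gives the same relative length, up to a bounded factor, to corresponding atoms $\Delta_j$. The remaining atom is a top of the next level, and has relative length $\asymp1$. This proves the first inequality, with no dependence on the size of $b_{i+1}$.

For the second put $n=m+i$. Let $\Delta\subset\Delta'\subset J_n$ be atoms of $\QQ_{n+k+l}$ and $\QQ_{n+k}$. An iterate $R$ of the first return map to $J_n$ carries $\Delta'$ onto a top of level $n+k$, and carries $\Delta$ onto an atom of $\QQ_{n+k+l}$ in $J_{n+k}$. By (R1) and (R2),
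$$\frac{|\Delta|}{|J_n|}=\frac{|\Delta'|}{|J_n|}\cdot\frac{|\Delta|}{|\Delta'|}\asymp\frac{|\Delta'|}{|J_n|}\cdot\frac{|R(\Delta)|}{|J_{n+k}|}.$$
The same relation holds between the images of these intervals under $H_t$. Divide the two relations and take logarithms.
\end{proof}

\subsection{Limits at deep levels}
The next lemma is due in substance to Sullivan \cite{Su} and to de Faria and de Melo \cite{dFdM}. We give the proof because we need it for a sequence of different maps.

\begin{lemma}\label{limit}
Take a sequence of members of a family with irrational rotation numbers, and a sequence of levels $n\to\infty$. Rescale affinely so that $c=0$ and $I_n=[0,1]$. Then along a subsequence the two generators of level $n$ converge uniformly to maps $\wh A$ and $\wh B$, on neighbourhoods of $[\wh B(0),0]$ and $[0,1]$ respectively. Each of them is $x\mapsto x^d$ followed by an increasing real analytic diffeomorphism. They commute near $0$, and
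$$\wh B(0)<0<\wh A\wh B(0)<\wh A(0)=1 .$$
\end{lemma}
\begin{proof}
We treat the generator $F^{q_{n+1}}-p_{n+1}$. The other one is handled in the same way at level $n-1$, since $I_{n+1}\subset I_{n-1}$ and $|I_{n-1}|\asymp|I_n|$.

Write $F^{q_{n+1}}=F^{q_{n+1}-1}\circ F$. When $I_n$ and $F(I_n)$ are rescaled to $[0,1]$, the first factor $F$ converges to $x^d$. By (R2) the second factor has bounded distortion on $K_n$, and its image has length $\asymp|I_n|$. So after rescaling it converges along a subsequence to a bi-Lipschitz map. We must show that this limit is an analytic diffeomorphism.

Put $K^j=F^j(K_n)$ for $0\le j<q_{n+1}$. By (R1) and (R2), $\sum|K^j|\leq C$ and $\max|K^j|\to0$. Each step $F:K^j\to K^{j+1}$ is one of two kinds. Away from $c$ it is a diffeomorphism with uniform $C^3$ bounds. Near $c$ it is such a diffeomorphism followed by $x\mapsto x^d$, on an interval avoiding $0$, and by a translation.

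Replace each of these diffeomorphisms by the M\"obius map which agrees with it at the endpoints and the midpoint of $K^j$. After rescaling to unit size the diffeomorphism has Schwarzian derivative $O(|K^j|^2)$. So the replacement changes the inverse branch $K^{j+1}\to K^j$ by $O(|K^j|^2)$ in the Poincar\'e metric of $K^j$, uniformly in the point.

The modified inverse branches are compositions of real M\"obius maps and $d$-th roots. They extend to univalent maps which preserve the upper and the lower half-plane. By the Schwarz lemma in the slit planes, they do not expand the Poincar\'e metrics of the intervals. The errors therefore add up, and the true inverse of $F^{q_{n+1}-1}$ differs from the modified one by at most $C\sum|K^j|^2\to0$. The rescaled modified maps form a normal family of univalent maps of slit planes, and their limit is not constant. So it is univalent, as required.

The commutation passes to the limit, and the inequalities follow from (R1).
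\end{proof}

\begin{lemma}\label{block}
For $\eps>0$ and $M\geq2$ there is an integer $N$ with the following property. If $t\in E_f[w]$, $i\geq N$, and
\begin{equation}\label{good}
b_{i+j}\leq M^j\quad\textrm{for all }j\geq1,
\end{equation}
then $\Phi_l(i)+C_0\leq\eps l$ for some $1\leq l\leq N$.
\end{lemma}
\begin{proof}
Otherwise there are $t_N$ and $i_N\geq N$ satisfying \eqref{good} with
\begin{equation}\label{contra}
\Phi_l(i_N)+C_0>\eps l\quad\textrm{for all }l\leq N .
\end{equation}
By \eqref{good} we may assume that for each $j$ the entry $b_{i_N+j}$ is eventually constant. By Lemma \ref{limit} we may assume that the rescaled generators of levels $m+i_N$ and $\wt m+i_N$ converge to analytic pairs $(\wh A_1,\wh B_1)$ and $(\wh A_2,\wh B_2)$.

Fix $l$. The endpoints of the atoms which enter $\Phi_l(i_N)$ are the images of the critical point under finitely many words in the generators. These words depend only on the entries $b_{i_N+1},\dots,b_{i_N+l}$, so the endpoints converge. By (R1) their limits are distinct. Hence the critical orbits of the two limit pairs are ordered in the same way, according to the infinite sequence of limiting entries.

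We now use Lanford's gluing construction \cite{La}. For each limit pair, identify the ends of $[\wh B(0),\wh A\wh B(0)]$ by means of $\wh A$, which is a local diffeomorphism at $\wh B(0)$. This gives a real analytic circle. The map equal to $\wh B\circ\wh A$ on the left of $0$ and to $\wh B$ on the right of $0$ descends to an analytic critical circle map of order $d$. The two circle maps have the same irrational rotation number, so by Theorem \ref{rigid} they are conjugate by a $C^1$ diffeomorphism $H$ with $H(0)=0$.

Extend $H$ to $[\wh A_1\wh B_1(0),1]$ by $\wh A_2\circ H\circ\wh A_1^{-1}$. The extension conjugates the two pairs. It is bi-Lipschitz, since both $D\wh A_1$ and $D\wh A_2$ are comparable to $|x|^{d-1}$. Consequently there is $C'$ such that $\lim_N\Phi_l(i_N)\leq C'$ for every $l$. This contradicts \eqref{contra} when $\eps l>C'+C_0$.
\end{proof}

\subsection{Uniformly almost Lipschitz conjugacies}
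We call $t\in E_f[w]$ \emph{noble} if $b_j=1$ for all large $j$. Its \emph{height} is then $Q(t)=\prod_jb_j$. The decomposition into blocks in the next proof is of a kind familiar from semi-uniform ergodic theorems \cite{SS}. The new point is the count of the levels where compactness fails.

\begin{prop}\label{uniform}
For every $\eps>0$ there is $C_\eps$ such that for all noble $t\in E_f[w]$ and all $k\geq1$,
$$\Phi_k(0)\leq\eps k+\eps\log Q(t)+C_\eps .$$
\end{prop}
\begin{proof}
Choose $M\ge2$ with $2C_0\leq\eps\log M$, and let $N$ be given by Lemma \ref{block}. Call $i\geq0$ \emph{bad} if \eqref{good} fails. Then there is $r>i$ with $r-i<\log b_r/\log M$. A given $r$ accounts for at most $\log b_r/\log M$ values of $i$. So there are at most $\log Q(t)/\log M$ bad indices.

We go from $i=0$ to $i=k$ in steps. If $i$ is not bad and $N\leq i\leq k-N$, we advance by the $l$ of Lemma \ref{block}. Otherwise we advance by $1$. By Lemma \ref{sub}, $\Phi_k(0)$ is at most the sum of the quantities $\Phi_l(i)+C_0$ over all steps.

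Steps of the first kind contribute at most $\eps k$ in total. Each step of the second kind contributes at most $2C_0$, and there are at most $2N+\log Q(t)/\log M$ of them. The claim follows with $C_\eps=4C_0N$.
\end{proof}

\begin{teor}\label{dyn}
There is $r>0$, and for every $\eps\in(0,1)$ there is $C_\eps$, such that for all noble $t\in E_f[w]$ and all intervals $I$ in the $r$-neighbourhood of $J_m$,
$$|H_t(I)|\leq C_\eps\,Q(t)^\eps\,|I|^{1-\eps}.$$
\end{teor}
\begin{proof}
Write $Q=Q(t)$, and suppose first that $I\subset J_m$. By (R1) there is $1\le k\leq C(1+\log(1/|I|))$ such that all atoms of $\QQ_{m+k}$ are shorter than $I$. The atoms in $J_m$ which meet $I$ have total length at most $3|I|$. Also $|J_m|\asymp|\wt J_{\wt m}|\asymp1$, because the levels are fixed. By Proposition \ref{uniform},
$$|H_t(I)|\leq C|I|\,e^{\Phi_k(0)}\leq C_\eps Q^\eps|I|^{1-C\eps}.$$
Since $\eps$ is arbitrary, this proves the estimate on $J_m$.

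It remains to treat neighbourhoods of the endpoints $A_t(c)$ and $B_t(c)$; the two cases are alike. By (R1) and (R2) there is an interval $U\subset J_m$ centred at $c$, of length independent of $t$, on which $DB_t(x)\asymp|x-c|^{d-1}$. Its image contains the $r$-neighbourhood of $B_t(c)$ for some $r>0$ independent of $t$.

Let $I=B_t(I')$ with $I'\subset U$, and put $y=\max_{x\in I'}|x-c|$. Then $|I|\asymp|I'|\,y^{d-1}$. We have $H_t(I)=\wt B_s(H_t(I'))$ and $D\wt B_s(x)\leq C|x-\wt c\,|^{d-1}$. The estimate on $J_m$, applied to $I'$ and to the intervals from $c$ to the points of $I'$, gives
$$|H_t(I)|\leq C_\eps Q^\eps|I'|^{1-\eps}\,\big(Q^\eps y^{1-\eps}\big)^{d-1}\leq C'_\eps Q^{d\eps}|I|^{1-\eps}.$$
Replace $\eps$ by $\eps/d$. An arbitrary interval in the $r$-neighbourhood of $J_m$ is a union of at most three intervals of the kinds considered.
\end{proof}

\section{Reaping in parameter space}\label{reap}
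We keep the notation of Section \ref{sow}. The first result is the counterpart on the circle of the principle of \cite{LP}: a modulus of continuity for the conjugacy at one parameter is a modulus of continuity for $\xi$ at that parameter.

\begin{teor}\label{transfer}
For every $r>0$ there are $L$ and $\delta_0>0$ with the following property. Let $t\in E_f[w]$, and let $\omega$ be a non-decreasing function with $|H_t(I)|\leq\omega(|I|)$ for all intervals $I$ in the $r$-neighbourhood of $J_m$. Then
$$|\xi(t_1)-\xi(t)|\leq\kappa\,\omega(L|t_1-t|)$$
for all $t_1\in E_f[w]$ with $|t_1-t|\leq\delta_0$.
\end{teor}
\begin{proof}
Let $L=\max(L_{q_m},L_{q_{m+1}})$, with $L_q$ from Lemma \ref{speed}. Write $J(t)$ for the interval $J_m$ of $F_t$. Its endpoints $A_t(c_t)$ and $B_t(c_t)$ are uniformly continuous in $t$. So we can choose $\delta_0\leq r/(2L)$ such that $J(t_1)$ lies in the $r/2$-neighbourhood of $J(t)$ whenever $|t_1-t|\le\delta_0$.

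Suppose $\tau=t_1-t>0$; for $\tau<0$ all inequalities are reversed. Put
$$s=\xi(t),\qquad s_1=\xi(t_1)>s,\qquad\sigma=\kappa\,\omega(L\tau).$$
We must show $s_1\leq s+\sigma$, and we may assume $s+\sigma\in\Lambda_g$.

Let $(x_k)$ be an orbit of the first return map of $F_{t_1}$ to $J(t_1)$. Then $x_{k+1}=X^{(k)}_{t_1}(x_k)$, where each letter $X^{(k)}$ is $A$ or $B$. By Lemma \ref{speed}(1), the point $X^{(k)}_t(x_k)$ belongs to $[x_{k+1}-L\tau,x_{k+1}]$, and this interval lies in the $r$-neighbourhood of $J(t)$. Therefore
\begin{align*}
H_t(x_{k+1})&\leq H_t\big(X^{(k)}_t(x_k)\big)+\omega(L\tau)\\
&=\wt X^{(k)}_s\big(H_t(x_k)\big)+\sigma/\kappa\ \leq\ \wt X^{(k)}_{s+\sigma}\big(H_t(x_k)\big),
\end{align*}
where the last step uses Lemma \ref{speed}(1) for $g$. Write
$$\wt X^{(k-1)}_{s+\sigma}\circ\dots\circ\wt X^{(0)}_{s+\sigma}=G_{s+\sigma}^{N_k}-P_k ,\qquad N_k\geq k.$$
All the maps are increasing, so induction gives
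$$G^{N_k}_{s+\sigma}(H_t(x_0))-P_k\geq H_t(x_k).$$
The right side is bounded. Hence
\begin{equation}\label{below}
N_k\,\rho_g(s+\sigma)-P_k\quad\textrm{is bounded below.}
\end{equation}

Let $i_k$ and $j_k$ count the letters $A$ and $B$ among the first $k$, and let $x$ be the tail of $t_1$. The orbit $(x_k)$ is bounded, so by \eqref{alpha} the sequence $i_k-xj_k$ is bounded. The parameter $s_1$ has the same tail, so
\begin{equation}\label{bounded}
N_k\,\rho_g(s_1)-P_k=\wt\alpha\,(i_k-xj_k)\quad\textrm{is bounded,}
\end{equation}
where $\wt\alpha$ is now taken at $s_1$. Subtract \eqref{bounded} from \eqref{below} and let $k\to\infty$. This gives $\rho_g(s+\sigma)\geq\rho_g(s_1)$. The value $\rho_g(s_1)$ is irrational and so is taken only at $s_1$. Thus $s+\sigma\geq s_1$.
\end{proof}

The constant in Theorem \ref{dyn} grows with the height of the base parameter. The next lemma shows that parameters of moderate height are plentiful.

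\begin{lemma}\label{noble}
There are $C$ and $\delta_1>0$ such that for all $t_1\in E_f[w]$ and $0<\delta\leq\delta_1$ there is a noble $t\in E_f[w]$ with $|t-t_1|\leq\delta$ and $Q(t)\leq C\delta^{-4}$.
\end{lemma}
\begin{proof}
Take $\delta_1\leq1$ smaller than the lengths of the tongues of $[w|0]$ and $[w|1]$. Then all rotation numbers on $[t_1-\delta,t_1+\delta]$ have the form $[w|x]$ with $x\in[0,1]$. The derivative of $x\mapsto[w|x]$ has modulus at most $1$. So by Lemma \ref{speed}(2) these $x$ fill an interval of length $\eta\geq\delta^2/(2\kappa^2)$.

Let $n=\lfloor3/\eta\rfloor+1$. The open middle third of the interval contains a fraction $[0;b_1,\dots,b_k]$ with denominator at most $n$, and hence with $b_1\cdots b_k\leq n$. The number $[0;b_1,\dots,b_k,n,1,1,\dots]$ is within $1/n<\eta/3$ of this fraction. It is therefore the tail of a parameter $t\in[t_1-\delta,t_1+\delta]$, and $Q(t)\leq n^2\leq16/\eta^2$.
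\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $r$ from Theorem \ref{dyn}. Let $t_1,t_2\in E_f[w]$, and suppose that $\delta=|t_1-t_2|$ is at most $\min(\delta_0/2,\delta_1)$. Let $t$ be given by Lemma \ref{noble}, so that $|t-t_1|$ and $|t-t_2|$ are at most $2\delta$. Theorems \ref{dyn} and \ref{transfer}, applied at $t$, give
$$|\xi(t_1)-\xi(t_2)|\leq2\kappa\,C_\eps\,Q(t)^\eps(2L\delta)^{1-\eps}\leq C'_\eps\,\delta^{1-5\eps}.$$
For larger $\delta$ this holds because $\xi$ is bounded. Since $\eps$ is arbitrary, $\xi$ is H\"older with every exponent less than $1$. Exchanging $f$ and $g$ gives the same for $\xi^{-1}$.
\end{proof}

\section{The derivative of $\xi$ at an unlocked parameter}\label{der}
We now prove Theorem \ref{derivative}. Write $F=F_{t_0}$ and $G=G_{s_0}$. In this section intervals and partitions refer to $G$, and we omit the tildes on them. For a continuous function $u$ on $\T$ put
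$$\mathcal Lu=u\circ G-DG\cdot u .$$
If $u$ is $C^1$ and $\psi$ is continuous, then conjugating $G+\tau\psi+o(\tau)$ by $\mathrm{id}+\tau u$ gives
\begin{equation}\label{change}
G+\tau(\psi+\mathcal Lu)+o(\tau),
\end{equation}
uniformly on $\R$. We shall see that, up to such changes of coordinates, a perturbation of $G$ is described by a single number.

\subsection{The invariant functional}
Measures annihilating the range of $\mathcal L$ are, up to a push-forward, the automorphic measures of exponent $-1$ of Douady and Yoccoz \cite{DY}. Goncharuk and Yampolsky \cite{GY} have used such measures to study Arnold tongues. We include a proof of the facts we need.

\begin{lemma}\label{unique}
There is at most one probability measure $\lambda$ on $\T$ with $\int\mathcal Lu\,d\lambda=0$ for all continuous $u$.
\end{lemma}
\begin{proof}
The condition says that $\nu:=G_*\lambda$ equals $DG\cdot\lambda$. It follows that for every Borel set $X$ and every $j\geq1$,
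\begin{equation}\label{auto}
\nu(X)=\int_{G^j(X)}DG^j\circ G^{-j}\,d\nu .
\end{equation}
Since $\nu$ determines $\lambda$, it suffices to show that \eqref{auto} has at most one probability solution. Let $\nu$ be one.

By (R1) and (R2), $DG^{q_{n+1}-1}(G(c))\asymp|I_n|^{1-d}$ and $DG(G^{q_{n+1}}(c))\le C|I_n|^{d-1}$. So $DG^{q_{n+1}}(G(c))$ is bounded. By \eqref{auto}, a point mass at $G(c)$ would force masses bounded below at infinitely many points. So there is none, and by \eqref{auto} again there is none on the forward orbit of $G(c)$. Thus the endpoints of all atoms are $\nu$-null.

By \eqref{auto} and (R2), the product $\nu(\Delta)|\Delta|$ is the same, up to a bounded factor, for all atoms $\Delta$ in the long tower of a given level.

Next, the long tower of level $n$ has mass bounded below. Indeed, for $1\leq j\leq q_n$ the intervals $G^j(I_{n+1})$ and $G^{q_n+j}(I_{n+1})\subset G^j(I_n)$ both belong to the long tower of level $n+1$. Also $G^j(I_n)$ and $G^j(I_{n+1})$ are adjacent atoms of $\QQ_n$. Hence
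$$\nu(G^j(I_{n+1}))\leq C\,\nu(G^j(I_n))\,\frac{|G^j(I_n)|}{|G^j(I_{n+1})|}\leq C'\,\nu(G^j(I_n)).$$
Summing over $j$, the short tower has at most $C'$ times the mass of the long one.

It follows that for $\Delta$ in the long tower of level $n$,
$$\nu(\Delta)\asymp|\Delta|^{-1}\Big/\sum_{j=1}^{q_{n+1}}|G^j(I_n)|^{-1},$$
and the right side does not involve $\nu$. Every atom belongs to some long tower, and the atoms shrink. So any two probability solutions satisfy $\nu_2\leq C\nu_1$.

Let $\beta$ be the largest number with $\beta\nu_2\leq\nu_1$. The measure $\nu_1-\beta\nu_2$ solves \eqref{auto}. If it were not zero, it would dominate a positive multiple of $\nu_2$, contrary to the choice of $\beta$. Hence $\nu_1=\nu_2$.
\end{proof}

\begin{lemma}\label{HB}
A measure $\lambda$ as in Lemma \ref{unique} exists. If $\psi$ is continuous and $\int\psi\,d\lambda>0$, there is a $C^1$ function $u$ with $\psi+\mathcal Lu>0$ everywhere.
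\end{lemma}
\begin{proof}
Suppose that for some continuous $\psi$ no such $u$ exists. Then the affine space $\psi+\mathcal L(C^1(\T))$ misses the open cone of positive continuous functions. By the Hahn--Banach theorem there is a probability measure which annihilates $\mathcal L(C^1(\T))$, and hence $\mathcal L(C^0(\T))$, and which gives $\psi$ a non-positive integral.

For $\psi=0$ there is indeed no such $u$. Otherwise, by \eqref{change}, $G$ would be conjugate to a map lying above $G+\eta$ for some $\eta>0$. The family $G+t$ would then take the irrational value $\rho(G)$ on $[0,\eta]$, contrary to Lemma \ref{speed}(3). This proves that $\lambda$ exists.

For general $\psi$, the measure found in the first paragraph is $\lambda$ by Lemma \ref{unique}. So $\int\psi\,d\lambda\leq0$ whenever $u$ does not exist.
\end{proof}

\subsection{Proof of Theorem \ref{derivative}}
By Theorem \ref{rigid} there is a $C^1$ diffeomorphism $H$ of $\R$, commuting with integer translations, with $H\circ F=G\circ H$. The functions $v$ and $\wt v$ are continuous, and they are positive by (F2). Since $DH$ is uniformly continuous,
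$$H\circ F_{t_0+\tau}\circ H^{-1}=G+\tau v_*+o(\tau),\qquad v_*=\big((DH\circ F)\cdot v\big)\circ H^{-1}>0 .$$
Put
$$\gamma=\frac{\int v_*\,d\lambda}{\int\wt v\,d\lambda}>0 ,$$
and let $\eps>0$. Apply Lemma \ref{HB} to $(\gamma+\eps)\wt v-v_*$ and to $v_*-(\gamma-\eps)\wt v$. We obtain $C^1$ functions $u_+$ and $u_-$ with
$$v_*+\mathcal Lu_+<(\gamma+\eps)\wt v,\qquad v_*+\mathcal Lu_->(\gamma-\eps)\wt v$$
everywhere on $\T$.

Let $\tau>0$ be small. By \eqref{change}, $F_{t_0+\tau}$ is conjugate to a map lying below $G_{s_0+(\gamma+\eps)\tau}$, and also to a map lying above $G_{s_0+(\gamma-\eps)\tau}$. Hence
$$\rho_g\big(s_0+(\gamma-\eps)\tau\big)\leq\rho_f(t_0+\tau)\leq\rho_g\big(s_0+(\gamma+\eps)\tau\big).$$
For small $\tau<0$ the inequalities are reversed. If $t_0+\tau\in E_f[w]$, then $\xi(t_0+\tau)$ is the only parameter where $\rho_g$ takes the value $\rho_f(t_0+\tau)$. In both cases we conclude that
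$$\left|\frac{\xi(t_0+\tau)-s_0}{\tau}-\gamma\right|\leq\eps .$$
So the derivative of $\xi$ at $t_0$ exists and equals $\gamma$. \qed

\end{document}
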